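\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{conjecture}[theorem]{Conjecture}

\newcommand{\DK}{DK_{N,d}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\tO}{\widetilde{O}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\pf}[1]{\noindent\textbf{Proof of #1}\ }
\def\qed{\hfill$\square$\bigskip}

\title{Sharp Bounds for Matchings and Independent Sets\\ of a Fixed Size in Regular Graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $2d$ divide $N$. We prove that among $d$-regular graphs on $N$ vertices, the disjoint union of $\frac{N}{2d}$ copies of $K_{d,d}$ has the most independent sets of every size. This settles a conjecture of J.~Kahn. We also prove the corresponding statement for matchings, the Upper Matching Conjecture of S.~Friedland {\it et al.}, for every degree and every size once $N$ exceeds an absolute constant. That conjecture therefore has at most finitely many exceptions. Both statements were previously known for $N$ sufficiently large in terms of $d$. Our proof for independent sets is an elementary induction, while the proof for matchings studies the partition function at complex arguments.
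\end{abstract}

\section{Introduction}

Which $d$-regular graph on $N$ vertices has the most matchings of a given size, and which has the most independent sets of a given size? When $2d|N$ the expected answer to both questions is $\DK$, the disjoint union of $\frac{N}{2d}$ copies of $K_{d,d}$. Carroll, Galvin and Tetali \cite{CGT} showed that this is correct to leading order on a logarithmic scale. In this paper we show that it is exactly correct for independent sets in all cases, and for matchings in all but at most finitely many. (Graphs are finite and simple, and logarithms are natural.)

Write $m_\ell(G)$ for the number of matchings of $G$ with $\ell$ edges. For perfect matchings the question is answered by Br\'egman's bound on permanents \cite{Bregman} and its extension to non-bipartite graphs by Kahn and Lov\'asz. Friedland, Krop and Markstr\"om \cite{FKM} proposed that the same graph is extremal for all sizes. We state their Upper Matching Conjecture as in \cite{CGT}, without assuming that $G$ is bipartite.

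\begin{conjecture}\label{conj-match}
If $G$ is $d$-regular on $N$ vertices and $2d|N$, then $m_\ell(G)\le m_\ell(\DK)$ for all $\ell$.
\end{conjecture}

The bound of \cite{CGT}, and its refinement by Ilinca and Kahn \cite{IK}, exceed $m_\ell(\DK)$ by a factor that is in general exponential in $N$. Davies, Jenssen, Perkins and Roberts reduced this factor to $2\sqrt N$ in \cite{DJPR}, and removed it in \cite{DJPR2} for $\ell\ge\varepsilon N$ and $N$ large in terms of $d$ and $\varepsilon$. The strongest earlier result that we know of is from \cite{DJP}. It also covers $i_t(G)$, the number of independent sets of $G$ with $t$ vertices.

\begin{theorem}\label{thm-DJP}
(Davies, Jenssen and Perkins) For each $d$ there is an $N(d)$ such that if $N\ge N(d)$, $2d|N$ and $G$ is $d$-regular on $N$ vertices, then $m_\ell(G)\le m_\ell(\DK)$ and $i_t(G)\le i_t(\DK)$ for all $\ell$ and $t$.
\end{theorem}

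This leaves a range of $N$ open for every degree, and it does not apply to dense graphs. We remove the dependence on $d$.

\begin{theorem}\label{thm-match}
There is an absolute constant $N_0$ with the following property. If $d\ge1$, $N\ge N_0$, $2d|N$ and $G$ is $d$-regular on $N$ vertices, then for $0\le\ell\le N/2$,
\[ m_\ell(G)\le m_\ell(\DK). \]
The inequality is strict for $4\le \ell\le N/2$ unless $G$ is isomorphic to $\DK$.
\end{theorem}

Theorem \ref{thm-match} falls short of Conjecture \ref{conj-match} by the finitely many graphs with fewer than $N_0$ vertices. We have not computed $N_0$, and the value that our proof gives would be far too large for an exhaustive search.

As in \cite{CGT,DJPR,DJPR2}, we pass from the partition function to its coefficients. Small matchings are governed by triangles and $4$-cycles, as in \cite{DJP}, but we need an estimate that is uniform in $d$. A complex analytic argument then reduces the problem to nearly perfect matchings in dense graphs. We treat these using the Gaussian representation of the partition function (see \cite{ACM}).

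\medskip

For independent sets we obtain a complete answer. The total number of independent sets was bounded by Kahn \cite{Kahn} for bipartite graphs. Galvin and Tetali \cite{GT} extended the bound to all weights, and Zhao \cite{Zhao} extended it to all regular graphs.

\begin{theorem}\label{thm-KZ}
(Kahn, Galvin and Tetali, Zhao) If $G$ is $d$-regular on $N$ vertices and $\lambda\ge0$, then $\sum_t i_t(G)\lambda^t\le\left(2(1+\lambda)^d-1\right)^{N/2d}$.
\end{theorem}

Kahn \cite{Kahn} conjectured that when $2d|N$ the inequality holds term by term.

\begin{conjecture}\label{conj-ind}
If $G$ is $d$-regular on $N$ vertices and $2d|N$, then $i_t(G)\le i_t(\DK)$ for all $t$.
\end{conjecture}

Progress on this conjecture ran parallel to that on matchings \cite{CGT,DJPR,DJPR2}, ending with Theorem \ref{thm-DJP}. We prove it in full.

\begin{theorem}\label{thm-ind}
If $d\ge1$, $2d|N$ and $G$ is $d$-regular on $N$ vertices, then for $0\le t\le N/2$,
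\[ i_t(G)\le i_t(\DK). \]
The inequality is strict for $4\le t\le N/2$ unless $G$ is isomorphic to $\DK$.

More generally, let $N$, $d$ and $r$ be any positive integers, and let $G$ have $N$ vertices, maximum degree at most $d$ and at least $rd^2$ edges. Then $G$ has no more independent sets of any size than the disjoint union of $r$ copies of $K_{d,d}$ and $N-2rd$ isolated vertices.
\end{theorem}

The proof deletes the closed neighborhood of a vertex and appeals to convexity. This kind of induction goes back to Shearer \cite{Shearer}, and deletion of closed neighborhoods gives lower bounds on numbers of independent sets in \cite{CR,BHK}. The convexity step, which pushes all degrees to $0$ or $d$, has a counterpart in \cite{DJPR}. The new ingredient is a piecewise linear interpolation between the extremal polynomials that survives the induction coefficient by coefficient. Section \ref{sec-ind} can be read independently of Section \ref{sec-match}.

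\section{Counting Matchings}\label{sec-match}

Throughout this section $N=2n=2rd$, $H=\DK$, and $G$ is a $d$-regular graph on $N$ vertices that is not isomorphic to $H$, so that $d\ge2$. The letters $c$ and $C$ denote positive absolute constants that may change from line to line. The partition function is $Z_G(z)=\sum_\ell m_\ell(G)z^\ell$.

We regard a path as a sequence of distinct vertices. The \emph{path forest} of $G$ has the paths of $G$ as its nodes and the one-vertex paths as its roots, and the children of a path are its extensions by one vertex at the end. We use the following results of Heilmann and Lieb \cite{HL} and Godsil \cite{Godsil}.

\begin{theorem}\label{thm-HL}
(Heilmann and Lieb, Godsil) We have $Z_G(z)=\prod_{i=1}^n(1+a_iz)$ with $0\le a_i\le4(d-1)$. For $j\ge1$, the number of closed walks of length $2j$ in the path forest that start at a root is $2\sum_i a_i^j$.
\end{theorem}

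Write $\hat a_i$ for the corresponding numbers for $H$, and set
\[ \Delta(z)=\log\frac{Z_H(z)}{Z_G(z)}=\sum_i\log(1+\hat a_iz)-\sum_i\log(1+a_iz). \]
Let $2n_0$ be the number of vertices of $G$ that do not lie in a $K_{d,d}$ component. After cancellation, each of the two sums has $n_0$ terms. The next statement is \cite[Theorem 3]{DJPR}.

\begin{theorem}\label{thm-occ}
(Davies, Jenssen, Perkins and Roberts) $\Delta'(\lambda)\ge0$ for all $\lambda>0$.
\end{theorem}

We begin with the behavior of $\Delta$ near $0$. Let $\tau$ be the number of triangles of $G$. Call a path $v_0v_1v_2v_3$ \emph{open} if $v_0$ and $v_3$ are not adjacent, and let $\omega$ be the number of open paths.

\begin{lemma}\label{lem-taylor}
There is an absolute constant $C_0\ge4$ such that
\[ \Delta(z)=\tau z^3f(z)+\frac{\omega}{8}z^4g(z), \]
where $f$ and $g$ are power series with constant term $1$ whose $j$th coefficients are at most $(C_0d)^j$ in absolute value. Moreover $\Delta(\lambda)\ge cn_0d^{-4}$ for all $\lambda\ge1/(8C_0d)$.
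\end{lemma}

\pf{Lemma \ref{lem-taylor}} Call a path $v_0\dots v_h$ \emph{good} if $v_i\sim v_k$ exactly when $k-i$ is odd. A good path has $d-\lceil h/2\rceil$ children, and all paths of $H$ are good. If a path is not good, take the least $k$ for which $v_0\dots v_k$ is not good. Then for some $i<k-1$, either $v_iv_{k-1}v_k$ is a triangle or $v_iv_{k-2}v_{k-1}v_k$ is open. So at most $h^2(6\tau d^{h-2}+\omega d^{h-3})$ paths of length $h$ are not good. There are none for $h\le1$, and exactly $6\tau$ for $h=2$.

By numbering the children of each node $1,2,\dots$, embed the path forests of $G$ and $H$ in the forest of $N$ infinite $d$-ary trees. A walk from a root that lies in just one of the two path forests visits a node of their symmetric difference whose parent lies in both. In $G$ this parent is a path that is not good. If it has length $h$, then at most $h$ of its children lie in the symmetric difference. At most $j4^jd^{j-h-1}$ closed walks of length $2j$ from a root visit a given node of depth $h+1$: we choose the pattern of steps toward and away from the root, the step that reaches the node, and the $j-h-1$ labels that are not then determined. By Theorem \ref{thm-HL},
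\[ \Big|\sum_ia_i^j-\sum_i\hat a_i^j\Big|\le j^54^j\left(6\tau d^{j-3}+\omega d^{j-4}\right). \]

For $j\le2$ the numbers of walks agree. For $j=3$ only the walks reaching depth $3$ matter, and $G$ has $6\tau$ fewer paths of length $3$ than $H$. For $j=4$ the numbers of walks not reaching depth $4$ differ by $O(\tau d)$, by the count above with $h=2$. The remaining walks correspond to paths of length $4$. A path $v_0v_1v_2v_3$ has $d-2$ children, plus one if it is open and minus one if $v_1\sim v_3$. So $G$ has $\omega+O(\tau d)$ more paths of length $4$ than $H$. The coefficient of $z^j$ in $\Delta$ is $(-1)^j(\sum a_i^j-\sum\hat a_i^j)/j$, and the first assertion follows.

Suppose that $v$ lies in no triangle and starts no open path, and let $u\sim v$. Then every neighbor of $u$ has the same neighborhood as $v$, so the component of $v$ is $K_{d,d}$. Hence $3\tau+\omega\ge2n_0$. At $\lambda=1/(8C_0d)$ we have $f,g\ge1/2$, so $\Delta(\lambda)\ge cn_0d^{-4}$. Theorem \ref{thm-occ} extends this to larger $\lambda$. \qed

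\begin{lemma}\label{lem-small}
If $\ell\le n/(8C_0)$ or $\ell=n$, then $m_\ell(G)\le m_\ell(H)$, with strict inequality when $\ell\ge4$.
\end{lemma}

\pf{Lemma \ref{lem-small}} For $\ell=n$, let $\lambda\to\infty$ in Lemma \ref{lem-taylor}. Otherwise we use the identity of power series
\[ Z_H-Z_G=\int_0^1Z_G^{1-s}Z_H^s\,\Delta\,ds. \]
Fix $s$ and write $Z_G^{1-s}Z_H^s=\sum_je_jz^j$. Taking the logarithmic derivative gives $je_j=\sum_{k=1}^j(-1)^{k-1}p_ke_{j-k}$, where $p_k=(1-s)\sum a_i^k+s\sum\hat a_i^k$. Here $p_1=nd$ and $0\le p_k\le nd(4d)^{k-1}$. We claim that $e_j\ge4C_0d\,e_{j-1}>0$ for $1\le j\le\ell$. Indeed, by induction,
\[ e_j\ge\frac{nd}{j}\,e_{j-1}\Big(1-\sum_{k\ge1}C_0^{-k}\Big)\ge4C_0d\,e_{j-1}. \]
So for $0\le j\le\ell$, the coefficient of $z^j$ in the product of $Z_G^{1-s}Z_H^s$ with either $f$ or $g$ is at least $e_j(1-\sum_{k\ge1}4^{-k})>0$. Since $\tau+\omega>0$, the lemma follows. \qed

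For the rest of the section we suppose that
\begin{equation}\label{hyp}
n/(8C_0)<\ell<n\qquad\mbox{and}\qquad m_\ell(G)\ge m_\ell(H),
\end{equation}
and show that $N$ is bounded. Set $p=n-\ell$. Choose a matching of $H$ with probability proportional to $\lambda^{\rm size}$, where $\lambda$ is such that the expected size is $\ell$. Let $\sigma^2$ be the variance of the size, and let $P=m_\ell(H)\lambda^\ell/Z_H(\lambda)$. Set $x=1/\lambda$ and $\delta=\Delta(\lambda)$.

\begin{lemma}\label{lem-reduce}
Under (\ref{hyp}) we have $P\ge c/\sqrt p$, $x\le Cp^2/n$ and $e^\delta\le C\sqrt p$. Furthermore
\[ p\le C\log^5d\qquad\mbox{and}\qquad r\le C\log^{29}d. \]
\end{lemma}

\pf{Lemma \ref{lem-reduce}} By Theorem \ref{thm-HL}, the size of the random matching is a sum of independent Bernoulli variables with means $\hat a_i\lambda/(1+\hat a_i\lambda)$. So $\sigma^2\le p$ and $\ell\le\lambda nd$, and Lemma \ref{lem-taylor} gives $\delta\ge cn_0d^{-4}$.

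Let $q$ be the number of unmatched vertices on one side of one copy of $K_{d,d}$. It has mean $\bar q=p/r$, variance $v=\sigma^2/r\le\bar q$, and third cumulant $\kappa_3\le v$. Its distribution is proportional to $\binom dqx^q/q!$, from which $\bar q^2+v=x(d-\bar q)$. Since $d-\bar q\ge d/(8C_0)$, we get $x\le C\bar q(\bar q+1)/d$. Thus $x\le Cp^2/n$ and $x\le C\bar q$. Applying $x\frac{d}{dx}$ to the identity gives $2\bar qv+\kappa_3=\bar q^2+v-xv$, so $v\ge\bar q^2/(2\bar q+x)\ge c\bar q$. Therefore
\[ cp\le\sigma^2\le p. \]
If a sum of independent Bernoulli variables has an integer mean, then that mean is a mode \cite{Darroch}. Chebyshev's inequality now gives $P\ge c/\sigma\ge c/\sqrt p$. By (\ref{hyp}) we have $Z_G(\lambda)\ge PZ_H(\lambda)$, so $e^\delta\le C\sqrt p$.

Next we show that $\Delta$ cannot be nearly constant on the circle $|z|=\lambda$. Suppose that for some $L>0$,
\begin{equation}\label{lip}
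|\Delta(\lambda e^{\ii\theta})-\delta|\le L\delta|\theta|\qquad\mbox{for }|\theta|<\theta_0:=\min\{\pi,1/(2L)\}.
\end{equation}
Let $\chi(\theta)=e^{-\ii\ell\theta}Z_H(\lambda e^{\ii\theta})/Z_H(\lambda)$. Then $|\chi(\theta)|\le e^{-\sigma^2(1-\cos\theta)}$, $\int_{-\pi}^\pi\chi=2\pi P$, and
\[ \frac{m_\ell(G)}{m_\ell(H)}=\frac1{2\pi P}\int_{-\pi}^\pi\chi(\theta)e^{-\Delta(\lambda e^{\ii\theta})}\,d\theta. \]
For $|\theta|<\theta_0$ we have $\re\Delta\ge\delta/2$, and so $|e^{-\Delta}-e^{-\delta}|\le L|\theta|\delta e^{-\delta/2}\le L|\theta|(1-e^{-\delta})$. The moduli of $Z_G(\lambda e^{\ii\theta})$ and $Z_H(\lambda e^{\ii\theta})$ decrease with $|\theta|$, so for $|\theta|\ge\theta_0$ both $|\chi|$ and $|\chi e^{-\Delta}|$ are at most $|\chi(\theta_0)|$. Hence (\ref{lip}) implies
\begin{equation}\label{ratio}
\frac{m_\ell(G)}{m_\ell(H)}\le e^{-\delta}+\frac{CL}{\sigma}(1-e^{-\delta})+C\sigma e^{-c\sigma^2/L^2},
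\end{equation}
where the last term is absent if $L\le1/(2\pi)$.

To verify (\ref{lip}) we use the following fact. If $D\ge2$ and $F$ is analytic on the closed unit disc, with $|F|\le e^D$ there and $|F|\le1$ on $[-1,0]$, then
\begin{equation}\label{twoconst}
|F(\xi)-F(0)|\le CD^2|\xi|\qquad\mbox{for }|\xi|\le D^{-2}.
\end{equation}
Indeed, on the half disc $\{|w|<1,\ \re w>0\}$ the bounded harmonic function $\frac4\pi\re\arctan w$ has boundary values $1$ on the arc and $0$ on the diameter. By the maximum principle, $\log|F(w^2)|\le\frac{4D}\pi\re\arctan w$. So $|F(\xi)|\le C$ for $|\xi|\le D^{-2}$, and the Schwarz lemma gives (\ref{twoconst}). We take $D=C\log d$ large enough that $1+2n_0/\delta\le e^D$.

First let $F(\xi)=\Delta(\lambda e^\xi)/\delta$. On the unit disc each term $\log(1+a\lambda e^\xi)$ has derivative of modulus at most $1$, so $|F|\le e^D$. Theorem \ref{thm-occ} gives $0\le F\le1$ on $[-1,0]$. Thus (\ref{lip}) holds with $L=CD^2$. As $1-e^{-\delta}\ge cd^{-4}$, the right side of (\ref{ratio}) is less than $1$ once $\sigma^2$ exceeds a large constant times $D^5$. This contradicts (\ref{hyp}), so $p\le CD^5$.

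To bound $r$ we work with
\[ \Phi(y)=\Delta(1/y)=\sum_i\log(y+\hat a_i)-\sum_i\log(y+a_i), \]
which is nonnegative and nonincreasing for $y>0$. The numbers $1/\hat a_i$ belonging to one copy of $K_{d,d}$ sum to $m_{d-1}(K_{d,d})/m_d(K_{d,d})=d$. So $\hat a_i\ge1/d$ and $\sum_i\hat a_i^{-2}\le U^{-2}$, where $U=1/(d\sqrt r)$. With $a=\min a_i$ we get $\Phi''(y)\ge(y+a)^{-2}-U^{-2}$. Taylor's formula at $x+U$ gives
\[ \delta=\Phi(x)\ge\int_0^Uu\,\Phi''(x+u)\,du\ge\log\frac{U}{x+a}-\frac32. \]
Since $e^\delta\le C\sqrt p$, there is a radius $R=c/(d\sqrt{rp})$ with $2R\le\min\{x+a,1/d\}$. On the disc $|y-x|\le R$ the function $\Phi$ is analytic and $|\Phi-\delta|\le2n_0$. So (\ref{twoconst}) applies to $F(\xi)=\Phi(x-R\xi)/\delta$. If $D^2x/R$ is below a small constant, we obtain (\ref{lip}) with $L=CD^2x/R\le1/(2\pi)$, and (\ref{ratio}) again contradicts (\ref{hyp}). As $x/R\le Cp^{5/2}/\sqrt r$, we conclude that $r\le Cp^5D^4\le CD^{29}$. \qed

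Lemma \ref{lem-reduce} bounds $N$ in terms of $d$, so it remains to contradict (\ref{hyp}) when $d$ exceeds an absolute constant. From now on asymptotic notation refers to $d\to\infty$ and is uniform in $G$ and $\ell$, and $\tO$ hides a fixed power of $\log d$. Thus $r,p=\tO(1)$, $x=\tO(1/d)$ and $\delta=O(\log\log d)$.

Let $V=V(G)$. For a symmetric matrix $B$ indexed by $V$ and for $w\in\mathbb C^V$, define
\[ M_B(w)=\sum_F\ \prod_{uv\in F}B_{uv}\prod_{v\notin V(F)}w_v=\prod_{v}\Big(w_v+\frac{\partial}{\partial z_v}\Big)e^{z^TBz/2}\Big|_{z=0}, \]
where $F$ runs over the matchings of the complete graph on $V$. Let $A$ be the adjacency matrix of $G$ divided by $d$, and put
\[ Y_G(\zeta)=M_A(\zeta\one)=\sum_km_k(G)d^{-k}\zeta^{N-2k}. \]
Then $\log(Y_H(\zeta)/Y_G(\zeta))=\Delta(1/(d\zeta^2))$. If $X$ is a complex linear image of a standard real Gaussian vector and $\E XX^T=A-E$, then $\E e^{X^Tz}=e^{z^T(A-E)z/2}$. This gives the Gaussian representation
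\begin{equation}\label{gauss}
Y_G(\zeta)=\E\,M_E(\zeta\one+X).
\end{equation}

We will use (\ref{gauss}) twice, each time with $E$ small. Write $\|E\|$ for the operator norm and $\|E\|_F$ for the Frobenius norm. We need the Hanson--Wright inequality in its moment generating form (see \cite{RV}): if $\xi$ has independent real coordinates of mean zero, bounded by $6$, and $B$ is real with $\|B\|\le c$, then $\E\exp(\xi^TB\xi-\E\,\xi^TB\xi)\le\exp(C\|B\|_F^2)$.

\begin{lemma}\label{lem-HW}
Let $E$ be real and symmetric with $\|E\|\le c$, let $w,s\in\mathbb C^V$, and set $h=w+Es$. There is a vector $h'$, with $h'_v=h_v$ when $|h_v|\ge\frac12$ and $|h'_v|=\frac12$ otherwise, such that
\begin{align*}
\log|M_E(w)|\le{}&\sum_v\log|h'_v|-\frac12\re\Big(s^TEs+\sum_v\frac{E_{vv}}{(h'_v)^2}\Big)\\
&+C\|E\|\sum_v\Big|s_v-\frac1{h'_v}\Big|^2+C\|E\|_F^2.
\end{align*}
\end{lemma}

\pf{Lemma \ref{lem-HW}} Let $f(z)=\exp(\frac12(z-s)^TE(z-s))$. Since $e^{z^TEz/2}=e^{(Es)^Tz-s^TEs/2}f(z)$, we have
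\[ M_E(w)=e^{-s^TEs/2}\prod_v\Big(h_v+\frac\partial{\partial z_v}\Big)f\,\Big|_{z=0}. \]
With $s$ and $f$ held fixed, the right side is affine in each $h_v$. By the maximum principle we may replace $h$ by a vector $h'$ of the required form without decreasing its modulus.

Let the $z_v$ be independent random points on the circle $|z|=4$, where $z_v$ has density $1+\frac18\re(\bar z/h'_v)\ge0$ with respect to the uniform distribution. Then $\E z_v=1/h'_v$ and $\E z_v^k=0$ for $k\ge2$, so
\[ \prod_v\Big(h'_v+\frac\partial{\partial z_v}\Big)f\,\Big|_{z=0}=\Big(\prod_vh'_v\Big)\E f(z). \]
Write $z-s=y+\xi$, where $y_v=1/h'_v-s_v$ and $\E\xi=0$. Then
\[ \log|f(z)|=\tfrac12\re y^TEy+\re\,(Ey)^T\xi+\tfrac12\re\xi^TE\xi. \]
The first term is at most $\|E\|\|y\|^2$. The second is a sum of independent bounded variables of mean zero, to which Hoeffding's lemma applies. The third has mean $-\frac12\re\sum_vE_{vv}(h'_v)^{-2}$. It is the difference of quadratic forms in the real and imaginary parts of $\xi$, and the Hanson--Wright inequality applies to each of these. H\"older's inequality combines the bounds to give the lemma. \qed

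Our first use of (\ref{gauss}) shows that $G$ is close to $H$. The spectral bound in the proof resembles McCullagh's approximation for permanents \cite{McC}.

\begin{lemma}\label{lem-close}
Under (\ref{hyp}), some copy of $H$ on $V$ contains all but $\tO(d^{6/5})$ edges of $G$.
\end{lemma}

\pf{Lemma \ref{lem-close}} Let $A$ have eigenvalues $\mu_j\in[-1,1]$ and real orthonormal eigenvectors $\psi_j$, with $\mu_1=1$ and $\psi_1=\one/\sqrt N$. Put $t_k=\sum_j\mu_j^k=\operatorname{tr}A^k\ge0$, so that $t_2=2r$. Set
\[ \zeta=d^{-9/10},\qquad\alpha=1-\zeta,\qquad\gamma=\frac1{r\log d},\qquad J=\{j:|\mu_j|\ge\gamma\},\qquad\Sigma=\sum_{|\mu_j|<1/2}\mu_j^2. \]
Then $|J|=\tO(1)$. Each row of $A$ has norm $d^{-1/2}$, so $\|\psi_j\|_\infty=\tO(d^{-1/2})$ for $j\in J$. We apply (\ref{gauss}) with
\[ X=\sum_{j\in J}\sqrt{\mu_j}\,g_j\psi_j,\qquad E=\sum_{j\notin J}\mu_j\psi_j\psi_j^T, \]
where the $g_j$ are independent standard real Gaussians and $\sqrt{\mu_j}$ is imaginary for $\mu_j<0$. We have $\|E\|\le\gamma$ and $\|E\|_F^2\le\Sigma$. As $A$ has zero diagonal, $\sum_vE_{vv}=-\sum_{j\in J}\mu_j$ and $\sum_v|E_{vv}|\le|J|$.

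Let $w=\zeta\one+X$. Since $E\bar w=0$, Lemma \ref{lem-HW} with $s=\bar w$ has $h=w$. Put $u_v=|w_v|^2-1$ and $\Psi_v=u_v-2\log\max\{|w_v|,\frac12\}$. Considering $|w_v|\ge\frac12$ and $|w_v|<\frac12$ separately, we find that $\Psi_v\ge c\min\{u_v^2,|u_v|\}$ and $|\bar w_v-1/h'_v|^2\le C\Psi_v$. So
\[ \log|M_E(w)|\le\frac{\|w\|^2-N}2-\frac{1-C\gamma}2\sum_v\Psi_v+\Theta+C\Sigma, \]
where $\Theta=-\frac12\re\sum_vE_{vv}(h'_v)^{-2}=\tO(1)$. We combine the first term with the Gaussian density by means of the identity
\[ \|w\|^2-\|g\|^2=2\zeta N-\zeta^2N-\sum_{j\in J}(1-|\mu_j|)g_j^2+\zeta\sum_vu_v-\zeta\|w-\one\|^2. \]
Here $\zeta u_v\le\gamma\Psi_v+C\zeta^2/\gamma$, and $N\zeta^2/\gamma=o(1)$. Because $1-|\mu_1|=0$, we may translate the variable of integration $g_1$ so that $w=\one+\sum_{j\in J}\sqrt{\mu_j}\,g_j\psi_j$. Then $\|w-\one\|^2=\sum_{j\in J}|\mu_j|g_j^2$, and we obtain
\begin{equation}\label{integral}
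Y_G(\zeta)\le\frac{e^{-N/2+\zeta N+C\Sigma+o(1)}}{(2\pi)^{|J|/2}}\int\exp\Big(-\frac12\sum_{j\in J}(1-\alpha|\mu_j|)g_j^2-\frac{1-C\gamma}2\sum_v\Psi_v+\Theta\Big)dg.
\end{equation}

Since $1-\alpha|\mu_j|\ge\zeta$, the region $\|g\|>d^{0.47}$ contributes at most $\exp(\tO(1)-d^{0.04}/4)$ to the integral, which is negligible. In the ball $\|g\|\le d^{0.47}$ we have $\|w-\one\|_\infty=\tO(d^{-0.03})$. There $\Theta=\frac\alpha2\sum_{j\in J}\mu_j+o(1)$ and $\Psi_v\ge(1-\gamma)u_v^2/2$, and the second derivative of $u_v^2$ with respect to $\re w_v$ is $8(\re w_v)^2+4u_v\ge8(1-\gamma)$.

Fix the $g_j$ with $\mu_j<0$, which fixes the imaginary part of $w$. On the resulting slice of the ball, the function
\[ \frac12\sum_{j\in J,\ \mu_j>0}(1-\alpha\mu_j)g_j^2+\frac{1-C\gamma}4\sum_vu_v^2 \]
is nonnegative, and its Hessian is at least the diagonal matrix with entries $1+\alpha\mu_j-C\gamma\mu_j$. It is therefore at least $\frac12\sum(1+\alpha\mu_j-C\gamma\mu_j)(g_j-g_j^0)^2$, where $g^0$ is its minimizer on the slice. We integrate over the slice and then over the other variables. The terms $C\gamma\mu_j$ cost a factor $e^{C\Sigma+o(1)}$, since at most $8r$ eigenvalues are $\frac12$ or more, and $\gamma\mu_j\le\mu_j^2$ for the rest. As $y-\log(1+y)\ge0$, we may extend the resulting sum over $J$ to all $j$:
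\begin{equation}\label{spectral}
\log Y_G(\zeta)\le-\frac N2+\zeta N+\frac12\sum_j\big(\alpha\mu_j-\log(1+\alpha\mu_j)\big)+C\Sigma+o(1).
\end{equation}
The sum over $j$ here equals $\sum_{k\ge2}(-\alpha)^kt_k/k$.

On the other hand, $Y_H(\zeta)^{1/r}=d!\,d^{-d}\sum_q\binom dq(d\zeta^2)^q/q!$. The terms with $q>d^{1/5}$ are negligible, and for the others $\binom dq=(1+O(d^{-3/5}))d^q/q!$. Stirling's formula and the Bessel estimate $\sum_qy^{2q}/q!^2=(1+O(1/y))e^{2y}/\sqrt{4\pi y}$, with $y=d\zeta$, give
\[ \log Y_H(\zeta)=-\frac N2+\zeta N-\frac r2\log(1-\alpha^2)+o(1). \]
Since $1/(d\zeta^2)\le\lambda$, Theorem \ref{thm-occ} gives $\log(Y_H(\zeta)/Y_G(\zeta))\le\delta$. With (\ref{spectral}), this yields
\begin{equation}\label{deficit}
\sum_{k\ge3\ {\rm odd}}\frac{\alpha^k}kt_k+\sum_{k\ge4\ {\rm even}}\frac{\alpha^k}k(t_2-t_k)\le C\Sigma+O(\log\log d).
\end{equation}
All terms on the left are nonnegative. For even $k\ge4$ we have $t_2-t_k\ge\frac34\Sigma$, so the left side is at least $c\Sigma\log d$. Hence both sides are $O(\log\log d)$.

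Let $k_0=2\lceil d^{4/5}\rceil$. For even $k$ the quantity $t_2-t_k$ is nondecreasing, so the terms with $k_0\le k\le1/\zeta$ show that
\[ t_2-t_{k_0}=\sum_j\mu_j^2(1-\mu_j^{k_0-2})=o(1). \]
Call $\mu_j$ \emph{large} if $\mu_j^{k_0-2}\ge\frac12$, in which case $1-\mu_j^{k_0-2}\ge ck_0(1-\mu_j^2)$. Then $\nu:=\sum_{\rm large}(1-\mu_j^2)=o(1/k_0)$, and the squares of the other eigenvalues sum to $o(1)$. As $t_2=2r$, exactly $2r$ eigenvalues are large, and the squares of the others sum to exactly $\nu$. So $t_2-t_4\le2\nu$. For odd $k$ with $3\le k\le k_0$ we get $t_k=\kappa+O(k\nu)=\kappa+o(1)$, where the integer $\kappa$ is the sum of the signs of the large eigenvalues. Now $t_k\ge0$ and (\ref{deficit}) force $\kappa=0$. Therefore
\begin{equation}\label{traces}
t_2-t_4=O(d^{-4/5})\qquad\mbox{and}\qquad t_3=O(d^{-4/5}).
\end{equation}

It remains to find the copy of $H$. For $u\sim v$, let $f(u,v)$ count the pairs in $N(u)\times N(v)$ that are not edges. Summing over ordered pairs of adjacent vertices gives $\sum f(u,v)=d^4(t_2-t_4)$ and $\sum|N(u)\cap N(v)|=d^3t_3$. We choose edges $u_iv_i$ for $i=1,\dots,r$ in turn. Let $W$ be the union of the sets $N(u_j)$ and $N(v_j)$ with $j<i$. Then $|V\setminus W|\ge2d$, and the number $e$ of edges leaving $W$ is at most $2\sum_{j<i}f(u_j,v_j)$. Take $u$ uniformly from $V\setminus W$ and $v$ uniformly from $N(u)$. By (\ref{traces}),
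\[ \E f(u,v)=O(d^{6/5}),\qquad\E|N(u)\cap N(v)|=O(d^{1/5}). \]
Also $\E\big(|N(u)\cap W|+|N(v)\cap W|\big)\le2e/d$, because a walk from $u$ into $W$ must use one of the $e$ edges. Let $u_iv_i$ be an outcome for which each of these three quantities is at most four times its mean.

We end with $2r$ sets $N(u_i)$, $N(v_i)$ of size $d$, which contain $\tO(d^{1/5})$ repetitions in all. Replacing repeated vertices by unused ones produces the classes of a copy of $H$. At most $\sum_if(u_i,v_i)+\tO(d^{6/5})=\tO(d^{6/5})$ of its edges are missing from $G$, and the two graphs have the same number of edges. \qed

\pf{Theorem \ref{thm-match}} By Lemmas \ref{lem-small} and \ref{lem-reduce}, it is enough to contradict (\ref{hyp}) for large $d$. Place $H$ on $V$ so as to minimize the number $b\ge1$ of \emph{bad} edges, meaning edges of $G$ that are not in $H$. Then $b=\tO(d^{6/5})$ by Lemma \ref{lem-close}. The sides of the components of $H$ partition $V$ into $2r$ classes, and we call the two classes of a component \emph{partners}. Let $b_v$ be the number of bad edges at $v$. Set
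\[ \beta=\min\{1,b/d\},\qquad\varepsilon=d^{-1/25},\qquad\mbox{so that}\quad d^{-1/4}\,b/d\le\varepsilon\beta. \]
Let $E=A-A_H$, where $A_H$ is the adjacency matrix of $H$ divided by $d$. Its diagonal is zero, and the nonzero entries of row $v$ are $b_v$ copies each of $1/d$ and $-1/d$. So $\|E\|\le\|E\|_F=2\sqrt b/d$. Put $\rho(w)=M_E(w)/\prod_vw_v$. Given angles $\theta_1,\dots,\theta_r$, let $s\in\mathbb C^V$ equal $e^{\ii\theta_i}$ and $e^{-\ii\theta_i}$ on the two classes of the $i$th component of $H$.

We first bound $\rho(w)$ when $\|w-s\|_\infty\le d^{-1/4}$. Let $\eta_v=\sum_uE_{uv}/(w_uw_v)=O(b_v/d)$. Apply Lemma \ref{lem-HW} with the vector $(1/w_v)$ in the role of $s$, so that $h_v=w_v(1+\eta_v)$. Whether or not $|h_v|\ge\frac12$, we have $\log|h'_v/w_v|\le\frac12(|1+\eta_v|^2-1)$ and $|1/w_v-1/h'_v|\le C|\eta_v|$. Hence
\[ \log|\rho(w)|\le\frac12\sum_v\big(\re\eta_v+|\eta_v|^2\big)+O(b^{3/2}/d^2). \]
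Replacing $w$ by $s$ changes $\eta_v$ by $O(d^{-1/4}b_v/d)$. So, with $\eta_v$ evaluated at $s$ from now on,
\begin{equation}\label{rho}
\log|\rho(w)|\le-\frac\Gamma2+O(\varepsilon\beta),\qquad\mbox{where}\quad\Gamma=-\sum_v\big(\re\eta_v+|\eta_v|^2\big).
\end{equation}

Since $s_us_v=1$ on the edges of $H$, we have $\eta_v=\frac1d\sum_{u:\,uv\ {\rm bad}}(\bar s_u\bar s_v-1)$ and $1+\eta_v=\frac1d\sum_{u\sim v}\bar s_u\bar s_v$, where $\sim$ is adjacency in $G$. Thus
\[ -2\re\eta_v=\frac1d\sum_{u:\,uv\ {\rm bad}}|s_u-\bar s_v|^2,\qquad-2\re\eta_v-|\eta_v|^2=\frac1{2d^2}\sum_{u,u'\sim v}|s_u-s_{u'}|^2. \]
Call $v$ \emph{heavy} if $b_v>d^{3/4}$. There are $k\le2bd^{-3/4}$ heavy vertices, and $k^2/d=O(\varepsilon\beta)$. The sum of $|\eta_v|^2$ over the other vertices is $O(d^{-1/4}b/d)=O(\varepsilon\beta)$. Let $B$ be the set of bad edges with no heavy end. As at most $k^2$ edges have two heavy ends, we obtain
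\begin{equation}\label{Gamma}
\Gamma=\frac1d\sum_{uv\in B}|s_u-\bar s_v|^2+\frac1{2d^2}\sum_{v\ {\rm heavy}}\ \sum_{u,u'\sim v}|s_u-s_{u'}|^2+O(\varepsilon\beta).
\end{equation}
The two sums form a nonnegative combination of terms $|s_Q-s_{Q'}|^2$, where $s_Q$ and $s_{Q'}$ are the values of $s$ on distinct classes $Q$ and $Q'$. The total weight of this combination is at least $|B|/d+\sum_{v\ {\rm heavy}}o_v/(2d)$, where $o_v$ is the number of neighbors of $v$ outside a class that contains the largest number of them.

We claim that this weight is at least $\beta/10$. Move each heavy vertex to the partner of the class just described. In the new partition, the number of edges of $G$ that do not join partners is $b'\le|B|+\sum_{v\ {\rm heavy}}o_v+k^2$. If all classes still have size $d$, then $b'\ge b$ by minimality. Otherwise some class has fewer than $d$ vertices. Every vertex of its partner then lies on an edge counted by $b'$, so $b'\ge(d-k)/2$. In both cases $b'\ge\beta d/4$, and the claim follows.

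Decreasing the weights if necessary, we get $\Gamma\ge\Gamma_0-O(\varepsilon\beta)$, where $\Gamma_0$ is such a combination with total weight exactly $\beta/10$ and with weights that do not depend on the angles. By (\ref{rho}),
\begin{equation}\label{gain}
|\rho(w)|\le1-\Gamma_0/4+O(\varepsilon\beta)\qquad\mbox{for }\|w-s\|_\infty\le d^{-1/4}.
\end{equation}
In the same region $\rho(w)-1=O(\beta)$. For $b\ge d$ this follows from (\ref{gain}), and for $b<d$ from the termwise bound $|\rho-1|\le(1+2/d)^{2b}-1$. The Schwarz lemma, on the complex line through $s$ and $w$, now gives
\begin{equation}\label{flat}
\rho(w)=\rho(s)+O(\varepsilon\beta)\qquad\mbox{for }\|w-s\|_\infty\le2d^{-1/3}.
\end{equation}

We are ready for the second use of (\ref{gauss}). Let $R_ie^{\ii\theta_i}$, $1\le i\le r$, be independent rotation invariant complex Gaussians with $\E R_i^2=1/d$, and let $X=R_is$ on the $i$th component of $H$. Then $\E XX^T=A_H$. With $w=\zeta\one+X$, we get $Y_G(\zeta)=\E M_E(w)$ and $Y_H(\zeta)=\E\prod_vw_v$. We now let $\zeta$ range over the complex circle of radius $\zeta_0=\sqrt{x/d}=\tO(1/d)$.

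The product $\prod_vX_v=\prod_iR_i^{2d}$ has mean $\Lambda=(d!/d^d)^r$. If we reweight the distribution by this product, then each $dR_i^2$ becomes a Gamma variable of shape $d+1$, while the angles remain uniform and independent of the radii. So the event $\mathcal A$ that $|R_i-1|\le d^{-1/3}$ for all $i$ fails with reweighted probability at most $e^{-cd^{1/3}}$. Bounding term by term, both $|M_E(w)|$ and $|\prod_vw_v|$ are at most
\[ (1+4/d)^{2b}(1+2\zeta_0)^N\prod_i(R_i^{2d}+4^{-d})=e^{\tO(d^{1/5})}\prod_i(R_i^{2d}+4^{-d}). \]
As $4^{-d}\le e^{-cd}\,d!/d^d$, the complement of $\mathcal A$ contributes at most $\Lambda e^{-cd^{1/3}}=O(\Lambda\varepsilon\beta)$ to either expectation. On $\mathcal A$ we may use (\ref{flat}), and
\[ \prod_vw_v=(1+O(\varepsilon))\,e^{\zeta S}\prod_iR_i^{2d},\qquad\mbox{where}\quad S=\sum_v\bar s_v=2d\sum_i\cos\theta_i. \]
Let $I=\E e^{\zeta_0S}\ge1$. Since $S$ is real and symmetrically distributed, $\E|e^{\zeta S}|\le2I$. So, uniformly on the circle,
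\begin{align*}
Y_H(\zeta)/\Lambda&=\E e^{\zeta S}+O(\varepsilon I),\\
\big(Y_G(\zeta)-Y_H(\zeta)\big)/\Lambda&=\E\big[e^{\zeta S}(\rho(s)-1)\big]+O(\varepsilon\beta I).
\end{align*}
We extract the coefficients of $\zeta^{2p}$ by Cauchy's formula. Let $T=(\zeta_0S)^{2p}/(2p)!\ge0$. Since $m_\ell(H)d^{-\ell}\zeta_0^{2p}=PY_H(\zeta_0)$, the first equation and Lemma \ref{lem-reduce} give $\E T\ge cI/\sqrt p$. The second equation and (\ref{gain}) give
\begin{equation}\label{final}
\big(m_\ell(G)-m_\ell(H)\big)d^{-\ell}\zeta_0^{2p}/\Lambda\le-\tfrac14\E[T\Gamma_0]+O(\varepsilon\beta\sqrt p)\,\E T.
\end{equation}

Finally, take distinct classes $Q$ and $Q'$, and fix every angle except the one belonging to $Q$. As a function of that angle, $T$ is a nonnegative trigonometric polynomial of degree at most $2p$, so its maximum is at most $4p+1$ times its mean. The angles for which $|s_Q-s_{Q'}|\le c/p$ have measure $O(c/p)$. For small $c$ they therefore carry at most half of the integral of $T$. It follows that $\E[T\Gamma_0]\ge c\beta p^{-2}\,\E T$. Since $\varepsilon p^{5/2}=o(1)$, the right side of (\ref{final}) is negative, which contradicts (\ref{hyp}). \qed

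\section{Counting Independent Sets}\label{sec-ind}

Fix $d\ge1$. In this section $Z_G=\sum_ti_t(G)\lambda^t$, and a prime denotes differentiation with respect to $\lambda$. For polynomials in $\lambda$, we write $P\preceq Q$ if all coefficients of $Q-P$ are nonnegative. Set
\[ y=1+\lambda,\qquad K=Z_{K_{d,d}}=2y^d-1. \]
Let $G_v$ be the graph obtained from $G$ by deleting $v$ and its neighbors. Counting independent sets with one marked vertex gives
\begin{equation}\label{deriv}
Z_G'=\sum_vZ_{G_v}.
\end{equation}

For integers $x$ and $m$, let $\cG(x,m)$ be the class of graphs with $x+m$ vertices, maximum degree at most $d$, and at least $md$ edges. We allow $m$ to be negative. The class is empty unless $|m|\le x$. Passing from $G$ to $G_v$ removes $1+d(v)$ vertices and at most $d\cdot d(v)$ edges, where $d(v)$ is the degree of $v$. So
\begin{equation}\label{closed}
G\in\cG(x,m)\quad\mbox{implies}\quad G_v\in\cG(x-1,m-d(v)).
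\end{equation}

We now define polynomials $F_x(m)$, all with constant term $1$, that will bound $Z_G$ on $\cG(x,m)$. For $1\le x\le d$ and all $m$, let
\[ F_x(m)=y^x+\frac mx(y^x-1). \]
For $x>d$ we specify $F_x$ at the \emph{breakpoints} $0,d,2d,\dots,\lfloor x/d\rfloor d$ and $x$ by
\[ F_x(id)=y^{x-id}K^i,\qquad F_x(x)'=2xF_{x-1}(x-d). \]
The two rules agree when $d|x$, and the first also holds for $x=d$. We interpolate linearly in $m$ between consecutive breakpoints, and extend the first linear piece to $[-d,d]$. Note that $F_x(id)$ is the partition function of $i$ copies of $K_{d,d}$ together with $x-id$ isolated vertices. By differentiating it, we see that for $x>d$,
\begin{equation}\label{rec}
F_x(m)'=(x-m)F_{x-1}(m)+2mF_{x-1}(m-d)\qquad\mbox{at every breakpoint $m$.}
\end{equation}
(At $m=x$ the first term is read as $0$, and (\ref{rec}) is the definition.)

For $x\ge d$ and $-d\le id<x$, let $S_i$ be the slope of $m\mapsto F_x(m)$ immediately to the right of $id$. It is a polynomial in $\lambda$ with constant term $0$.

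\begin{lemma}\label{lem-slopes}
If $x\ge d$ and $0\le id<x$, then $S_{i-1}\preceq S_i\preceq2S_{i-1}$. The coefficient of $\lambda$ in every slope is $1$. For $i\ge1$, the coefficients of $\lambda^2,\dots,\lambda^x$ in $S_i-S_{i-1}$ are positive.
\end{lemma}

\pf{Lemma \ref{lem-slopes}} We have $S_{-1}=S_0$, and if $i\ge0$ and $(i+1)d\le x$ then
\[ dS_i=y^{x-(i+1)d}K^i(y^d-1). \]
For these slopes the assertions follow from $K-y^d=y^d-1$ and $2y^d-K=1$.

There remains the last slope $S_j$ when $x=jd+s$ with $j\ge1$ and $0<s<d$. Let $B=F_{x-1}((j-1)d)$. Let $T$ and $T_-$ be the slopes of $F_{x-1}$ immediately to the right and left of $(j-1)d$. By the case already treated, $0\preceq T_-\preceq T\preceq2T_-$. From (\ref{rec}),
\begin{align*}
F_x(x)'&=2x(B+sT),\\
F_x(jd)'&=s(B+dT)+2jdB,\\
F_x((j-1)d)'&=(s+d)B+2(j-1)d(B-dT_-).
\end{align*}
Taking differences, we find
\[ S_j'=B+(2x-d)T,\qquad S_{j-1}'=B+sT+2(j-1)dT_-. \]
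Hence
\[ S_j'-S_{j-1}'\succeq(s+d)T,\qquad2S_{j-1}'-S_j'\succeq B-dT=y^{s-1}K^{j-1}\succeq0. \]
The constant term of $S_j'$ is $1$, and the coefficients of $\lambda,\dots,\lambda^{x-1}$ in $T$ are positive. Integrating with respect to $\lambda$ gives all the assertions. \qed

The inequality $S_{i-1}\preceq S_i$ says that each coefficient of $F_x(m)$ is convex in $m$. The inequality $S_i\preceq2S_{i-1}$ will let us extend (\ref{rec}), as an inequality, to the points between breakpoints.

\begin{lemma}\label{lem-main}
If $x\ge1$, $m\ge-d$ and $G\in\cG(x,m)$, then $Z_G\preceq F_x(m)$. If moreover $0<m<x$ and $d$ does not divide $m$, then the inequality is strict for the coefficients of $\lambda^2,\dots,\lambda^x$.
\end{lemma}

\pf{Lemma \ref{lem-main}} Suppose first that $m\le0$, and let $k=\min\{x,d\}$. Binomial coefficients are convex in their nonnegative upper argument, so
\[ Z_G\preceq y^{x+m}\preceq\Big(1+\frac mk\Big)y^x-\frac mk\,y^{x-k}=F_x(m). \]

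For $m>0$ we use induction on $x$. Deleting edges destroys no independent sets, so we may assume that $G$ has exactly $md$ edges, and then $\sum_vd(v)=2md$. If $x=1$, then $G$ is a single edge and $Z_G=1+2\lambda=F_1(1)$. If $x\ge2$, then (\ref{deriv}), (\ref{closed}) and induction give
\begin{equation}\label{step}
Z_G'\preceq\sum_vF_{x-1}(m-d(v)).
\end{equation}
As $Z_G$ and $F_x(m)$ have the same constant term, it is enough to bound the right side by $F_x(m)'$.

If $x\le d$, then the right side of (\ref{step}) equals
\begin{equation}\label{base}
(x+m)y^{x-1}-m(2d-x-m)\frac{y^{x-1}-1}{x-1}.
\end{equation}
This suffices, because $F_x(m)'=(x+m)y^{x-1}$ and $m\le x\le d$.

If $x>d$ and $m=x$, then $G$ is $d$-regular, and the right side of (\ref{step}) is $F_x(x)'$ by definition.

Now let $x>d$ and $m<x$. By convexity,
\begin{equation}\label{chord}
F_{x-1}(m-d(v))\preceq\Big(1-\frac{d(v)}d\Big)F_{x-1}(m)+\frac{d(v)}dF_{x-1}(m-d).
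\end{equation}
Summing over the $x+m$ vertices gives $Z_G'\preceq(x-m)F_{x-1}(m)+2mF_{x-1}(m-d)$. If $m$ is a breakpoint of $F_x$, we are done by (\ref{rec}). Otherwise $m$ lies strictly between consecutive breakpoints $m_0=id$ and $m_1$. With $S_{i-1}$ and $S_i$ denoting slopes of $F_{x-1}$, we claim that
\begin{equation}\label{slack}
F_x(m)'-(x-m)F_{x-1}(m)-2mF_{x-1}(m-d)=(m-m_0)(m_1-m)(2S_{i-1}-S_i).
\end{equation}
Indeed, replace each of the three functions of $m$ on the left by its relevant linear piece. The result is a quadratic in $m$ with leading coefficient $S_i-2S_{i-1}$, and by (\ref{rec}) it vanishes at $m_0$ and $m_1$. The right side of (\ref{slack}) has nonnegative coefficients by Lemma \ref{lem-slopes}. This proves $Z_G\preceq F_x(m)$.

For the second assertion we must show that $F_x(m)'-Z_G'$ has positive coefficients in degrees $1,\dots,x-1$. If $x\le d$, this is visible in (\ref{base}). If $m<d<x$, it follows from (\ref{slack}), since $2S_{-1}-S_0=y^{x-1-d}(y^d-1)/d$. If $m>d$, then (\ref{slack}) and Lemma \ref{lem-slopes} handle degree $1$. For the higher degrees, take a vertex $v$ with $d(v)>0$. If $d(v)=d$, we apply the second assertion inductively to $G_v\in\cG(x-1,m-d)$. If $d(v)<d$, then the difference between the two sides of (\ref{chord}) is a positive multiple of $S_i-S_{i-1}$, because $m-d<id<m$. Lemma \ref{lem-slopes} finishes the proof. \qed

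\pf{Theorem \ref{thm-ind}} A graph with $N$ vertices, maximum degree at most $d$ and at least $rd^2$ edges lies in $\cG(N-rd,rd)$. By Lemma \ref{lem-main},
\[ Z_G\preceq F_{N-rd}(rd)=y^{N-2rd}K^r. \]
This is the general assertion of the theorem, and the case $N=2rd$ is Conjecture \ref{conj-ind}.

For strictness, let $G$ be $d$-regular and not isomorphic to $\DK$, so that $d\ge2$, and put $n=N/2=rd$. We have
\begin{equation}\label{first}
(K^r-Z_G)'=\sum_v\big(F_{n-1}(n-d)-Z_{G_v}\big),
\end{equation}
and each summand has nonnegative coefficients. It is enough to find one summand whose coefficients are positive in degrees $3,\dots,n-1$. Note that $G_v$ has exactly $(n-d)d$ edges if $v$ lies in no triangle, and more otherwise.

If $r=1$, then by Mantel's theorem some $v$ lies in a triangle. Then $G_v$ has $d-1$ vertices and at least one edge, so $y^{d-1}-Z_{G_v}\succeq\lambda^2y^{d-3}$, as required.

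If $r\ge2$, we claim that some $G_v$ has a spanning subgraph $G^*$ with exactly $(n-d)d$ edges and with a vertex $u$ of degree $k$, where $0<k<d$. If $G$ has no triangle, take $v$ in a component other than $K_{d,d}$, let $G^*=G_v$, and take $u$ at distance $2$ from $v$ with $N(u)\ne N(v)$. Otherwise take $v$ in a triangle, and delete edges of $G_v$ until $(n-d)d+1$ remain. Pick one of these. If it has an end of degree at least $2$, delete it, and if not, delete any other edge. This proves the claim.

Now $Z_{G_v}\preceq Z_{G^*}$, and the inductive step in the proof of Lemma \ref{lem-main} shows that
\[ \big(F_{n-1}(n-d)-Z_{G^*}\big)'\succeq F_{n-2}(n-d-k)-Z_{G^*_u}. \]
Since $0<n-d-k<n-2$ and $d$ does not divide $n-d-k$, the right side has positive coefficients in degrees $2,\dots,n-2$. So the summand of (\ref{first}) corresponding to $v$ has positive coefficients in degrees $3,\dots,n-1$. \qed

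\end{document}
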